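# Curves on a very general abelian variety have superpolynomial genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every curve on a very general principally polarized abelian variety of dimension $g$, in any characteristic, has geometric genus at least $g^{(1/12-o(1))\log_2 g}$. In particular, such a variety is not a quotient of a Jacobian of dimension polynomial in $g$. The best previous bound, due to Pirola, was quadratic. The proof is by tropicalization. We also show that the least genus of a tropical curve in a very general principally polarized tropical abelian variety is $g^{\Theta(\log g)}$.

## 1. Introduction

For an abelian variety $A$ over an algebraically closed field, let $\gamma(A)$ be the least genus of a smooth projective connected curve with a nonconstant map to $A$. Equivalently, it is the least geometric genus of a curve in $A$. It is an isogeny invariant, and any Jacobian that surjects onto $A$ has dimension at least $\gamma(A)$.

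### Previous results

Let $A$ be very general of dimension $g\ge4$. Counting moduli gives $\gamma(A)\ge (g^2+g)/6+1$. Over $\mathbb C$ the problem was studied by Bardelli, Ciliberto and Verra [BCV], and Pirola [P] proved in 1995 that
$$\gamma(A)\ge g(g-1)/2+1 .$$
To my knowledge this has remained the best lower bound; see [Ts, §1] and [Al]. The known upper bounds come from complete intersections and are of factorial type. Tsimerman [Ts, Question 1.1] asks for the value of $\gamma(A)$ over any algebraically closed field and stresses the gap between these bounds. Chen and Martin [CM] also ask about its rate of growth.

Two related invariants have seen recent progress. Martin [Ma], following Voisin [V], proved a linear lower bound for the gonality of curves in $A$. Engel and Schreieder [ES] proved that the class of any curve is an exponentially large multiple of the minimal class. Neither result improves the genus bound. Note that multiplication by $n$ produces curves of bounded geometric genus and unbounded degree.

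### New results

We show that $\gamma(A)$ is not bounded by any polynomial in $g$. Logarithms are to base $2$. For $m\ge4$ put
$$\beta(m)=\tfrac1{12}(\log m)^2-C\log m\,\log\log m,$$
where $C$ is a sufficiently large absolute constant.

**Theorem 1.** *Let $A$ be the geometric generic principally polarized abelian variety of dimension $g\ge 4$ in any characteristic, or a very general one over an uncountable algebraically closed field. Then*
$$\gamma(A)\ \ge\ 2^{\beta(g)}=g^{(1/12-o(1))\log g}.$$

Over $\mathbb C$ the same bound follows for every polarization type, by isogeny.

Theorem 1 comes from a criterion for individual abelian varieties. For $x\in\mathbb R^g$, let $\operatorname{rk}(x)$ be the dimension of the $\mathbb Q$-span of its coordinates. For a lattice $\Lambda\subset\mathbb R^g$ put
$$m(\Lambda)=\min\{\operatorname{rk}(\lambda):0\ne\lambda\in\Lambda\}.$$

**Theorem 2.** *Let $\mathbb K$ be an algebraically closed field, complete for a nontrivial non-Archimedean real valuation. Let $A$ be an abelian variety over $\mathbb K$ with $A^{\rm an}=(\mathbb G_m^g)^{\rm an}/M$, and let $\Lambda=\operatorname{val}(M)\subset\mathbb R^g$. If $m=m(\Lambda)\ge4$, then $\gamma(A)\ge2^{\beta(m)}$.*

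The criterion also applies to families with only $g$ moduli.

**Corollary 3.** *Let $\mathfrak o$ be the ring of integers of any totally real field of degree $g\ge4$. For very general $z\in\mathbb H^g$, the abelian variety $A_z=\mathbb C^g/(\mathfrak oz+\mathfrak o)$ satisfies $\gamma(A_z)\ge2^{\beta(g)}$.*

A *tropical curve* in $\mathbb R^g/\Lambda$ is a finite connected metric graph $\Gamma$ with a nonconstant continuous map $h:\Gamma\to\mathbb R^g/\Lambda$ such that:

- on each oriented edge $e$, the map $h$ is affine with derivative $v_e\in\mathbb Z^g$;
- at each vertex the outgoing derivatives sum to zero (the balancing condition).

Its *genus* is $b_1(\Gamma)$.

**Theorem 4.**

(a) *If $m=m(\Lambda)\ge4$, every tropical curve in $\mathbb R^g/\Lambda$ has genus at least $2^{\beta(m)}$.*

(b) *For every positive definite symmetric real $g\times g$ matrix $Q$, with $g\geq2$, the torus $\mathbb R^g/Q\mathbb Z^g$ contains a tropical curve of genus at most $g^{O(\log g)}$.*

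A very general $Q$ has $m(Q\mathbb Z^g)=g$ (see §4). So Theorem 4 solves the tropical version of the problem, up to the constant in the exponent.

We do not determine the exact growth of $\gamma(A)$, and our improvement on Pirola's bound is for large $g$. By (b), an exponential lower bound cannot follow from the existence of a tropical curve alone.

### Method and credits

The strategy is the one Tyomkin [T] used to prove Zariski's dimension bound on toric surfaces in arbitrary characteristic. One passes to a non-Archimedean field and chooses the data so that their valuations are in general position. One then attaches to each algebraic curve a tropical curve of no larger genus, and argues combinatorially, so that the characteristic plays no role. In [T] the general data are point conditions. Here they are the periods.

The count of parameters used in [T] would give only a quadratic bound here. We replace it by a volume growth estimate in the metric $\operatorname{rk}(x-y)$. If balls in the lifted curve grow too slowly, we build a partition of unity from functions with values in an exterior algebra, and this contradicts the balancing condition.

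Treating generic tropical periods as $\mathbb Q$-independent variables follows Kontsevich and Zharkov [Z]. The exterior algebra plays the role that holomorphic forms play in Mumford's method for zero-cycles, as used in [V]. Test functions on graphs appear, in a different way, in [ES]. The selection of scales is modelled on Gromov's good-ball argument [G].

## 2. Large ideals in an exterior algebra

Let $V=\mathbb Q^g$ and $E=\bigwedge V$. All ideals of $E$ below are graded, hence two-sided. For an ideal $I$ and $p\in[0,1]$ define
$$\delta_p(I)=\sum_{k=0}^g\dim(E/I)_k\;p^k(1-p)^{g-k}.$$
Enlarging $I$ can only decrease $\delta_p(I)$, and $\delta_p(E)=0$.

**Lemma 5.** *For ideals $I,J$ of $E$:*

1. $\delta_p(I\cap J)\le\delta_p(I)+\delta_p(J)$;
2. $\delta_{p+q}(IJ)\le\delta_p(I)+\delta_q(J)$ *whenever* $p+q\le1$;
3. $\delta_p(I)$ *is nonincreasing in* $p$.

*Proof.* Part 1 holds because $E/(I\cap J)$ embeds in $E/I\oplus E/J$.

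Order the standard monomials $b_S$, for $S\subset\{1,\dots,g\}$, by the value of $\sum_{i\in S}2^i$. Let $\operatorname{in}(I)$ be the set of $S$ such that $b_S$ is the leading monomial of a homogeneous element of $I$. It contains exactly $\dim I_k$ sets of size $k$. Hence $\delta_p(I)$ is the probability that $S\notin\operatorname{in}(I)$, when $S$ contains each index independently with probability $p$.

If $S\in\operatorname{in}(I)$ and $S'\in\operatorname{in}(J)$ are disjoint, multiplying the corresponding elements shows that $S\cup S'\in\operatorname{in}(IJ)$. Now put each index, independently, in $S$ with probability $p$, in $S'$ with probability $q$, and in neither otherwise. The union bound gives part 2. Part 3 is the case $J=E$. ∎

The function $d(x,y)=\operatorname{rk}(x-y)$ is a translation-invariant, integer-valued metric on $\mathbb R^g$. Let $D=\operatorname{Hom}_{\mathbb Q}(\mathbb R,\mathbb Q)$. Applying $f\in D$ to each coordinate of $x\in\mathbb R^g$ gives a vector $f(x)\in V$. The linear map $D\to V$, $f\mapsto f(x)$, has rank $\operatorname{rk}(x)$.

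Let $\mathcal A$ be the algebra of functions $\mathbb R^g\to E$ generated by the constants $E$ and the functions $x\mapsto f(x)$, for $f\in D$. It is graded and stable under translations. For $U,U'\subset\mathbb R^g$ put
$$I(U,U')=\{c\in E:\ \text{some }\theta\in\mathcal A\text{ equals }c\text{ on }U\text{ and }0\text{ on }U'\}.$$
This is an ideal of $E$. It is unchanged if $U$ and $U'$ are translated by the same vector.

**Lemma 6 (separation).** *Let $U$ and $U'$ be finite sets within $d$-distance $r$ of points $a$ and $a'$ respectively, where $r$ is an integer. If $R=d(a,a')>2r$, then*
$$\delta_p(I(U,U'))\le|U|\,|U'|\,(1-p)^{R-2r}.$$

*Proof.* Choose a subspace $F\subset D$ that $f\mapsto f(a-a')$ maps isomorphically onto an $R$-dimensional subspace $W\subset V$. Define a graded algebra homomorphism
$$\Phi:\textstyle\bigwedge(F\oplus F)\to\mathcal A,\qquad \Phi(f,f')(x)=f(x-a)+f'(x-a').$$
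Write $\bigwedge(F\oplus F)=\bigwedge F\otimes\bigwedge F$. Let $I_1$ be the ideal of elements of the first factor whose image under $\Phi$ vanishes on $U$. Let $I_2$ be the ideal of elements of the second factor whose image vanishes on $U'$.

On the degree $j$ part of the first factor, evaluation at $x\in U$ is the $j$-th exterior power of a linear map of rank at most $r$. So $I_1$ has codimension at most $|U|\binom rj$ in degree $j$, and similarly for $I_2$. Therefore the ideal
$$\mathfrak I=I_1\otimes\textstyle\bigwedge F+\bigwedge F\otimes I_2$$
has codimension at most $|U||U'|\binom{2r}k$ in degree $k$.

Let $\Delta=\{(-f,f):f\in F\}$. The function $\Phi(-f,f)$ is the constant $f(a-a')$. Hence $\Phi$ identifies $\bigwedge\Delta$ with the constants $\bigwedge W$. The ideal $I_0=\Phi(\mathfrak I\cap\bigwedge\Delta)$ of $\bigwedge W$ satisfies the same bound on codimensions as $\mathfrak I$.

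Each $c\in I_0$ can be written as $\theta_1+\theta_2$ with $\theta_i\in\mathcal A$, $\theta_1|_U=0$ and $\theta_2|_{U'}=0$. Then $\theta_2|_U=c$, so $I_0E\subset I(U,U')$. As graded vector spaces, $E/I_0E\cong(\bigwedge W/I_0)\otimes\bigwedge(V/W)$. It follows that
$$\delta_p(I_0E)\le|U||U'|\sum_k\binom{2r}kp^k(1-p)^{R-k}=|U||U'|(1-p)^{R-2r}.\qquad∎$$

## 3. Proof of Theorem 4(a)

### 3.1. Setup

Let $h:\Gamma\to\mathbb R^g/\Lambda$ be a tropical curve. By balancing, $h$ contracts every edge ending in a leaf and is affine across every two-valent vertex. Delete leaves repeatedly and suppress two-valent vertices. What remains is either a circle with one vertex or a graph with all valences at least $3$. In both cases the number $N$ of vertices satisfies $N\le2b_1(\Gamma)$. So it suffices to bound $N$ from below.

Let $X\subset\mathbb R^g$ be the set of all lifts of images of vertices. It consists of at most $N$ orbits of $\Lambda$. Orient the edges of $\Gamma$ and lift them to $\mathbb R^g$ in all possible ways. A lifted edge $e$ has endpoints $e^\pm\in X$ with
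$$e^+-e^-=\ell_ev_e,$$
where $\ell_e>0$ is its length. In particular $d(e^+,e^-)\le1$. Each point of $X$ is an endpoint of finitely many lifted edges, and the balancing condition holds there.

Put $B(x,r)=\{y\in X:d(x,y)\le r\}$. If $2r<m$, this ball meets each orbit at most once. Thus
$$|B(x,r)|\le N\qquad\text{whenever }2r<m.\tag{1}$$

Let $\mathcal O$ be the graded algebra of functions $\theta:X\to E$ such that
$$\theta(e^+)-\theta(e^-)\in v_eE\qquad\text{for every lifted edge }e.\tag{2}$$
It contains the restrictions of all elements of $\mathcal A$, because $f(e^+)-f(e^-)=f(\ell_e)v_e$. Let $\mathcal O^\Lambda$ be the subalgebra of $\Lambda$-periodic functions. The set
$$\mathcal T=\Big\{\sum_{\lambda\in\Lambda}\theta(\,\cdot+\lambda):\ \theta\in\mathcal O\text{ has finite support}\Big\}$$
is a graded two-sided ideal of $\mathcal O^\Lambda$. For a $\Lambda$-invariant subset $Y\subset X$, define an ideal of $E$ by
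$$J(Y)=\{c\in E:\ c\equiv H \bmod\mathcal T\text{ for some }H\in\mathcal O^\Lambda\text{ vanishing outside }Y\}.$$
Then $J(X)=E$ and $J(\emptyset)=E\cap\mathcal T$.

### 3.2. The obstruction from balancing

**Lemma 7.** $\delta_{1/2}(J(\emptyset))\ge1/2$.

*Proof.* Choose $f\in D$ that does not vanish on the positive number $\sum_{e\subset\Gamma}\ell_e|v_e|^2$. The matrix $\sum_{e\subset\Gamma}f(\ell_e)v_ev_e^{\mathsf T}$ has nonzero trace, so it has a nonzero column $w$, say the $i$-th. With $\alpha(x)=f(x_i)\in\mathbb Q$, we have
$$w=\sum_{e\subset\Gamma}\alpha(\ell_ev_e)\,v_e\ne0.$$

Suppose that $c=\sum_\lambda\theta(\cdot+\lambda)$ is constant, where $\theta\in\mathcal O$ has finite support. Sum over all lifted edges, using first balancing and then (2):
$$0=\sum_ev_e\wedge\big(\alpha(e^+)\theta(e^+)-\alpha(e^-)\theta(e^-)\big)=\sum_e\alpha(\ell_ev_e)\,v_e\wedge\theta(e^-).$$
Grouping together the lifts of each edge of $\Gamma$, we see that the right side is $w\wedge c$. Hence $c\in wE$. So $J(\emptyset)\subset wE$, and $\delta_p(wE)=1-p$. ∎

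### 3.3. Removing points of slow growth

Call a set *$s$-separated* if any two distinct points in it are at distance greater than $s$.

**Proposition 8.** *Let $r,K\ge1$ be integers with $16r<m$, and let $Z\subset Y\subset X$ be $\Lambda$-invariant. Suppose that for each $z\in Z$, every $2r$-separated subset of $Y\cap B(z,7r)$ has at most $K$ elements. Then there is an ideal $I\subset E$ such that*
$$J(Y)\,I^{K^2}\subset J(Y\setminus Z),\qquad\text{and}\qquad\delta_p(I)\le N^4\exp(-pr)\ \text{ for all }p.$$

*Proof.* Let $I$ be the intersection of the ideals $I(B(z,2r),B(y,2r))$ over all $z,y\in X$ with $d(z,y)=5r$. If there are no such pairs, put $I=E$. By (1), there are at most $N^2$ such pairs up to translation by $\Lambda$, and each of the balls has at most $N$ points. Lemmas 5 and 6 give $\delta_p(I)\le N^4(1-p)^r\le N^4\exp(-pr)$.

*Step 1: bump functions.* For $z\in Z$ let $S_z=\{y\in Y:d(z,y)=5r\}$. We claim that for each $c\in I^K$ there is $\theta_z\in\mathcal A$ equal to $c$ on $B(z,2r)$ and to $0$ on $S_z$.

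Take a maximal $2r$-separated subset $\{y_1,\dots,y_k\}$ of $S_z$. Then $k\le K$, and the balls $B(y_i,2r)$ cover $S_z$. By linearity we may assume that $c=c_1\cdots c_K$ with $c_i\in I$. For $i\le k$ choose $\vartheta_i\in\mathcal A$ equal to $c_i$ on $B(z,2r)$ and to $0$ on $B(y_i,2r)$. The product $\theta_z=\vartheta_1\cdots\vartheta_kc_{k+1}\cdots c_K$ proves the claim.

If $H\in\mathcal O^\Lambda$ vanishes outside $Y$, then
$$H\,\theta_z\,\mathbf 1_{B(z,5r)}\ \text{ lies in }\mathcal O\text{ and has finite support.}\tag{3}$$
Indeed, (2) needs checking only on edges with exactly one endpoint in $B(z,5r)$. That endpoint is at distance exactly $5r$ from $z$. So either $H$ or $\theta_z$ vanishes there, and the function in (3) is zero at both endpoints.

*Step 2: a coloured cover.* Let $P$ be a maximal $\Lambda$-invariant $2r$-separated subset of $Z$. Each orbit is itself $7r$-separated, since $m>7r$. So by maximality the balls $B(z,2r)$, for $z\in P$, cover $Z$.

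By hypothesis, each point of $P$ is within distance $7r$ of at most $K-1$ other points of $P$. Colouring the finitely many orbits greedily, we can write $P=P_1\sqcup\dots\sqcup P_K$ with each $P_i$ invariant and $7r$-separated.

*Step 3: removing one colour.* Fix $i$ and $c\in I^K$. Choose $\theta_z$ as in Step 1 for one point $z$ in each orbit of $P_i$, and extend this choice by translation. The function
$$\varphi=\sum_{z\in P_i}\theta_z\mathbf 1_{B(z,5r)}$$
is a finite sum at each point and is periodic. It equals $c$ on $B(z,2r)$ for each $z\in P_i$, because $P_i$ is $7r$-separated.

Let $H\in\mathcal O^\Lambda$ vanish outside $Y$. By (3), $H\varphi\in\mathcal T$. Hence $H'=H(c-\varphi)$ lies in $\mathcal O^\Lambda$ and is congruent to $Hc$ modulo $\mathcal T$. It vanishes wherever $H$ does, and also on $B(z,2r)$ for every $z\in P_i$.

Now apply Step 3 successively for $i=1,\dots,K$, with arbitrary elements $c^{(i)}\in I^K$. The result is congruent to $Hc^{(1)}\cdots c^{(K)}$ and vanishes outside $Y\setminus Z$. This proves the inclusion. ∎

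### 3.4. Iteration over scales

Let $L=\log m$. By enlarging $C$ we may assume that $m$ exceeds any given absolute constant. We may also assume $N\le2^{L^2}$, since otherwise the bound holds. Put
$$r_j=8^j\lceil L^4\rceil,\qquad K_j=\lfloor8^{j/2}\rfloor,\qquad n_j=K_0\cdots K_{j-1},\qquad p_j=\frac1{2L\,8^j},$$
with $n_0=1$. Let $t$ be the largest integer with $2r_t<m$. Then $t\le L/3$ and $t=L/3-O(\log L)$.

Define invariant sets by $Y_0=X$ and
$$Y_{j+1}=\{y\in Y_j:\ |B(y,r_{j+1})|\ge n_{j+1}\}.$$
Thus $|B(y,r_j)|\ge n_j$ for every $y\in Y_j$.

Let $j<t$ and $z\in Y_j\setminus Y_{j+1}$. Consider a $2r_j$-separated subset of $Y_j\cap B(z,7r_j)$. The balls of radius $r_j$ about its points are disjoint, lie in $B(z,r_{j+1})$, and have at least $n_j$ points each. Since $|B(z,r_{j+1})|<K_jn_j$, there are fewer than $K_j$ of them.

Proposition 8 therefore gives ideals $I_j$ with
$$J(Y_j)\,I_j^{K_j^2}\subset J(Y_{j+1}),\qquad\delta_{p_j}(I_j)\le N^4\exp(-L^3/2).$$
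Since $J(Y_0)=E$, we get $\prod_{j<t}I_j^{K_j^2}\subset J(Y_t)$. Moreover $\sum_{j<t}K_j^2p_j\le1/2$ and $\sum_{j<t}K_j^2\le m$. By Lemma 5, for large $m$,
$$\delta_{1/2}(J(Y_t))\le mN^4\exp(-L^3/2)\le2^{L+4L^2}\exp(-L^3/2)<\tfrac12.$$
By Lemma 7, $Y_t$ is not empty. Applying (1) to a point of $Y_t$ gives $N\ge n_t$. Therefore
$$\log N\ge\sum_{j<t}\Big(\frac{3j}2-1\Big)=\frac34t^2-O(t)=\frac{L^2}{12}-O(L\log L).$$
Since $b_1(\Gamma)\ge N/2$, this proves Theorem 4(a). ∎

## 4. Algebraic curves

### Proof of Theorem 2

We use the following standard facts about the Berkovich analytification of a smooth projective connected curve $\mathcal C$ over $\mathbb K$; see [BPR].

- The space $\mathcal C^{\rm an}$ has a skeleton $\Gamma$. This is a finite connected metric graph, and $b_1(\Gamma)$ is at most the genus of $\mathcal C$. Its vertices are points of type 2, and its open edges are skeleta of open annuli. Its complement is a disjoint union of open discs, each with a single boundary point, which lies on $\Gamma$.
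- The valuation of an analytic unit is constant on an open disc. On the skeleton of an open annulus it is affine with integer slope.
- (Slope formula.) For a nonzero rational function $\phi$, the outgoing slopes of $\operatorname{val}\phi$ at a point $x$ of type 2 sum to zero.

The slope formula also holds for an analytic unit $u$ defined near $x$. Indeed, $\mathbb K(\mathcal C)$ is dense in the completed residue field at $x$. So some rational function $\phi$ satisfies $|u-\phi|<|u|$ at $x$, and then $|u|=|\phi|$ near $x$.

The quotient map $(\mathbb G_m^g)^{\rm an}\to A^{\rm an}$ is a topological covering and a local isomorphism. Coordinatewise valuation induces a continuous map $\tau:A^{\rm an}\to\mathbb R^g/\Lambda$; see [BR, §4]. Let $\iota:\mathcal C\to A$ be nonconstant, and put $h=\tau\circ\iota^{\rm an}$.

The map $\iota^{\rm an}$ lifts to $(\mathbb G_m^g)^{\rm an}$ near each point. It also lifts on each disc and annulus, since these are simply connected. A lift is a $g$-tuple of units. By the facts above, $h$ is constant on each disc of $\mathcal C^{\rm an}\setminus\Gamma$, affine with integral derivative on each edge of $\Gamma$, and balanced at each vertex of $\Gamma$.

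If $h|_\Gamma$ were constant, then $h$ would be constant. The covering is trivial over the preimage under $\tau$ of a small ball, so $\iota^{\rm an}$ would lift globally to $(\mathbb G_m^g)^{\rm an}$. As $\mathcal C$ is proper, $\iota$ would be constant, a contradiction.

Thus $h|_\Gamma$ is a tropical curve whose genus is at most that of $\mathcal C$. Theorem 4(a) finishes the proof. ∎

### Passing to the generic point

**Lemma 9.** *The invariant $\gamma$ is unchanged by extensions of algebraically closed fields. In a polarized abelian scheme over an irreducible variety, its value on the geometric generic fibre is at least its value on any geometric fibre.*

*Proof.* For the first statement, base change gives one inequality. For the other, spread out a curve and a nonconstant map over a variety over the smaller field, and specialize to a general closed point.

For the second statement, choose a discrete valuation ring whose generic and closed points map to the two points in question. Take a curve with a nonconstant map to the geometric generic fibre. After a finite extension, the curve and the map are defined over the fraction field, and the curve has a regular semistable model. After blowing up closed points, the map extends to the model.

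Every component of the geometric special fibre has geometric genus at most that of the generic curve. The pullback of a relatively ample bundle has positive degree on the generic fibre, hence on the special fibre. So some component is not contracted. ∎

**Proof of Theorem 1.** Let $k$ be the algebraic closure of the prime field. The field of Hahn series $\mathbb K=k((t^{\mathbb R}))$ is complete and algebraically closed.

For a positive definite symmetric real matrix $Q$, let $M\subset(\mathbb K^*)^g$ be generated by the columns of the matrix $(t^{Q_{ij}})$. A symmetric period matrix with positive definite valuation defines a principally polarized abelian variety ([BL, §2], [FvdP, Ch. 6]). So there is such a variety $A_Q$ with $A_Q^{\rm an}=(\mathbb G_m^g)^{\rm an}/M$ and $\Lambda=Q\mathbb Z^g$.

Choose $Q$ so that its entries $Q_{ij}$, for $i\le j$, are linearly independent over $\mathbb Q$. Let $0\ne u\in\mathbb Z^g$ and $a\in\mathbb Q^g$ satisfy $a^{\mathsf T}Qu=0$. Independence gives $au^{\mathsf T}+ua^{\mathsf T}=0$, which forces $a=0$. Thus $m(\Lambda)=g$, and Theorem 2 gives $\gamma(A_Q)\ge2^{\beta(g)}$.

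Fix $n\ge3$ prime to the characteristic. The moduli space over $k$ of principally polarized abelian $g$-folds with symplectic level $n$ structure is irreducible and carries a universal family [FC]. The variety $A_Q$ is a geometric fibre of this family. Lemma 9 gives the bound for the geometric generic fibre.

Over an uncountable field, a point outside the countably many proper closed subvarieties defined over $k$ lies over the generic point. So Lemma 9 also gives the very general case. ∎

**Proof of Corollary 3.** Let $b_1,\dots,b_g$ be a basis of $\mathfrak o$, and let $\sigma$ run over its real embeddings. Choose $y_\sigma>0$ so that $\xi(a)=\sum_\sigma y_\sigma\sigma(a)$ is injective on $\mathfrak o$. This only requires avoiding countably many hyperplanes.

The matrix $Q_{ij}=\xi(b_ib_j)$ is positive definite. Identify $\mathfrak o$ with $\mathbb Z^g$. For $0\ne u\in\mathfrak o$, the coordinates $\xi(b_iu)$ of $Qu$ are independent over $\mathbb Q$. Hence $m(Q\mathbb Z^g)=g$.

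Form $A_Q$ as above, with $k=\overline{\mathbb Q}$. Identify $\mathbb G_m^g$ with $\operatorname{Hom}(\mathfrak o,\mathbb G_m)$. Then $M$ consists of the maps $a\mapsto t^{\xi(ua)}$, for $u\in\mathfrak o$, so it is stable under $\mathfrak o$. Thus $\mathfrak o$ acts on $A_Q$, symmetrically for the polarization, and $A_Q$ defines a point of a Hilbert modular variety with level structure.

By Theorem 2 and Lemma 9, the bound holds at very general complex points of the component containing this point. Up to isogeny, that component parametrizes the varieties $A_z$, for $z\in\mathbb H^g$. ∎

## 5. Proof of Theorem 4(b)

This section is not needed for the lower bounds. We first construct a small balanced graph with weights of both signs, and then make the weights positive.

### 5.1. Conventions

A *bar* is a triple $(x,y;v)$ with $x,y\in\mathbb R^g$, $v\in V$, and $y-x=\ell v$ for some real $\ell$. Its *weight* on the segment $[x,y]$ is $\operatorname{sign}(\ell)|v|$. Its *boundary* is
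$$([y]-[x])\otimes v\in\mathbb Q[\mathbb R^g]\otimes V.$$
Bars with $x=y$ or $v=0$ are discarded. A *chain* is a finite sum of bars. We may subdivide bars and add weights on overlaps without changing the boundary.

Suppose a nonzero chain of $n$ bars has nonnegative total weight everywhere, and its boundary vanishes modulo $\Lambda=Q\mathbb Z^g$. Merge the overlaps on each line, clear denominators, and take a connected component modulo $\Lambda$. This gives a tropical curve with at most $2n$ edges. So it suffices to find such a chain with $n=g^{O(\log g)}$.

For $B\in GL_g(\mathbb Q)$, a suitable integer multiple of $B^{-1}$ carries tropical curves for $BQB^{\mathsf T}$ to tropical curves for $Q$ with the same graph. The matrices $BQB^{\mathsf T}$ are dense in the positive definite cone. We may therefore assume that $Q$ has positive entries and is within $\varepsilon$ of the identity.

At the end we will choose a large integer $T$, depending only on $g$, and then $\varepsilon$ with $T\varepsilon$ very small. The word *bounded* and the symbol $O_g$ refer to bounds that depend only on $g$, and not on $T$ or $\varepsilon$. The standard basis of $\mathbb R^g$ is $e_1,\dots,e_g$.

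A bar is *light* if it has bounded weight and its segment has the form $a+\sigma'$, where $a=O_g(T\varepsilon)$ and $\sigma'$ lies in a coordinate $2$-plane and in $\{|x|_1\le0.6\}$. Write $b\sim b'$ if $b-b'$ is, modulo $\Lambda$, the boundary of a chain of $g^{O(\log g)}$ light bars.

### 5.2. Relations

Let $x\in\mathbb R^g$ and $s\in\mathbb R$ be $O_g(T\varepsilon)$, let $t\in\mathbb Q$ be bounded, and let $j\ne k$. Then
$$[x+se_j]\otimes e_j\sim[x]\otimes e_j,\tag{4}$$
$$([x+tse_k]-[x])\otimes e_j\sim-t\,([x+se_j]-[x])\otimes e_k.\tag{5}$$
Relation (4) uses one bar. Relation (5) uses the bar $(x,\,x+s(e_j+te_k);\,e_j+te_k)$ and two applications of (4).

Fix $j$. For $\mathbf t=(t_k)_{k\ne j}\in\mathbb Q^{g-1}$ put
$$P_j(\mathbf t)=T\sum_{k\ne j}t_kQ_{jk}e_k.$$
For a formal sum $\mu=\sum_ic_i[\mathbf t_i]$ and a polynomial $\phi$, put
$$P_j(\mu)=\sum_ic_i[P_j(\mathbf t_i)]\otimes e_j,\qquad \mu(\phi)=\sum_ic_i\phi(\mathbf t_i).$$
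A polynomial is *multi-affine* if it has degree at most one in each variable.

**Lemma 10.** *Let $\mu$ have at most $n=O(g)$ terms, with bounded rational coefficients and points. If $\mu(\phi)=0$ for all multi-affine $\phi$, then $P_j(\mu)\sim0$.*

*Proof.* We use induction on the number $r$ of coordinates that are allowed to vary among the points $\mathbf t_i$. Let $F(r)$ be the largest number of bars needed.

If $r=1$, the hypothesis says that $\sum c_i=\sum c_it_i=0$. Then (5) gives the result, with $F(1)=O(n)$.

For $r>1$, split the varying coordinates into two halves and write $\mathbf t_i=(y_i,z_i)$. Let $\nu(y)$ be the vector of multi-affine monomials in $y$. Among the $\nu(y_i)$, choose a basis $\{\nu(b)\}$ of their span with maximal volume. By Cramer's rule,
$$\nu(y_i)=\sum_b\alpha_{ib}\,\nu(b)\qquad\text{with }\alpha_{ib}\in\mathbb Q,\ |\alpha_{ib}|\le1.$$
Choose a basis $\{\nu(b')\}$ for the $z_i$ in the same way.

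By induction we may replace each $[(y_i,z_i)]$ by $\sum_b\alpha_{ib}[(b,z_i)]$. We may then replace each $[(b,z_i)]$ by the corresponding combination of the $[(b,b')]$. The resulting sum still annihilates all multi-affine polynomials. It is therefore zero, because the vectors $\nu(b)\otimes\nu(b')$ are independent.

All weights remain bounded, and $F(r)\le(n+n^2)F(\lceil r/2\rceil)$. Hence $F(g-1)=g^{O(\log g)}$. ∎

### 5.3. A balanced chain

Put
$$q_j=\sum_{k\ne j}Q_{jk}e_k,\qquad\lambda_j=Q_{jj}e_j+q_j\in\Lambda,\qquad s_j=Q_{jj}-T\sum_{k\ne j}Q_{jk}.$$
Let $G$ be the chain that contains, for each $j$:

- the bar $(-s_je_j,\,s_je_j;\,Te_j)$;
- the path from $s_je_j-\lambda_j$ to $-s_je_j+\lambda_j$ made of bars $(x_{jk},y_{jk};Te_j+e_k)$, taken in increasing order of $k\ne j$, with $y_{jk}-x_{jk}=2Q_{jk}(Te_j+e_k)$.

All weights of $G$ are positive. The terms involving $Te_j$ in its boundary cancel modulo $\Lambda$, leaving
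$$\sum_{j\ne k}([y_{jk}]-[x_{jk}])\otimes e_k.$$

Put $\kappa=1/T$. If we set the $j$-th coordinate of $x_{jk}$ to zero, we obtain $P_j(\mathbf t^{(k)})$, where $t^{(k)}_i=\kappa$ for $i<k$ and $t^{(k)}_i=-\kappa$ for $i\ge k$. Apply (4), and (5) with $t=1$ and $s=2TQ_{jk}$. This gives
$$\partial G\sim\sum_jP_j(\mu_j),\qquad\mu_j=-\sum_{k\ne j}\big([\mathbf t^{(k)}+2e_k]-[\mathbf t^{(k)}]\big).$$

For multi-affine $\phi$, put $\psi(s)=\phi(s\mathbf 1)$, where $\mathbf 1=(1,\dots,1)$, and
$$\nabla\psi(s)=\frac{\psi(s+\kappa)-\psi(s-\kappa)}{2\kappa}.$$
An increment of $\phi$ along $2e_k$ is $T$ times its increment along $2\kappa e_k$. So the sum defining $\mu_j(\phi)$ telescopes, and $\mu_j(\phi)=-2\nabla\psi(0)$.

On polynomials of degree less than $g$, Taylor's formula gives $\nabla\psi=\psi'+\kappa^2\psi'''/6+\cdots$. Inverting, $\psi'=(1+\kappa^2\mathcal R)\nabla\psi$, where the operator $\mathcal R$ has bounded rational coefficients. By Lagrange interpolation there are bounded $c_s\in\mathbb Q$, independent of $\psi$, such that
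$$\psi'(0)=\nabla\psi(0)+\kappa\sum_{s=0}^{g-1}c_s\nabla\psi(s).$$

For each $j$ and $s$, add to $G$ the bar
$$\big(P_j(s\mathbf 1)-Q_{jj}e_j,\ P_j(s\mathbf 1)+Q_{jj}e_j;\ c_se_j\big).$$
Cut off its two outer quarters and translate them towards the origin by $\mp\lambda_j$. It then consists of three light bars. Modulo $\Lambda$, its boundary is
$$c_s\,P_j\big([(s-\kappa)\mathbf 1]-[(s+\kappa)\mathbf 1]\big).$$

Adding these terms to $\mu_j$ gives a formal sum with $O(g)$ terms, whose value on $\phi$ is
$$-2\psi'(0)=-2\sum_{k\ne j}\big(\phi(e_k)-\phi(0)\big).$$
By Lemma 10, the total boundary is therefore equivalent to
$$-2\sum_{j\ne k}\big([TQ_{jk}e_k]-[0]\big)\otimes e_j.$$
Since $Q_{jk}=Q_{kj}$, the terms $(j,k)$ and $(k,j)$ cancel by (5).

We have thus found a chain $G'$ of $g^{O(\log g)}$ light bars such that $\partial(G+G')=0$ modulo $\Lambda$.

### 5.4. Making the weights positive

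Let the *star* $S(c,\rho)$ be the union of the $g$ segments $[c-\rho e_i,c+\rho e_i]$. Put $\eta=1/(20g)$.

**Lemma 11.** *Let $\eta<\rho\le1$. Let $\sigma$ be a segment of rational direction that lies in a plane $c+\langle e_i,e_k\rangle$ and in $\{|x-c|_1\le\rho-\eta\}$. Then there is a chain of $O(1)$ bars, with zero boundary, whose weight is at least $\mathbf 1_\sigma-400g\,\mathbf 1_{S(c,\rho)}$.*

*Proof.* Work in the plane, with $c=0$. Choose an affine function $a$ that vanishes on $\sigma$ and has a rational gradient of norm between $1$ and $2$. Consider the convex functions
$$u_0=200g\,|x|_1,\qquad u_1=200g(\rho-\eta/2)+\max(0,a).$$
Near $\sigma$ we have $u_1>u_0$. For $|x|_1\ge\rho$ we have $a(x)\le4|x|_1$ and $u_0(x)-200g(\rho-\eta/2)\ge5|x|_1$. So $u_0>u_1$ there.

Thus $u=\max(u_0,u_1)-u_0$ is piecewise affine with rational gradients, and is supported in $\{|x|_1<\rho\}$. Give each edge of its corner locus the jump of the normal derivative as weight. This defines a chain whose vectors are the jumps of the gradient, rotated by a right angle. Its boundary is zero, because the jumps around each vertex sum to zero.

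The convex function $\max(u_0,u_1)$ contributes nonnegative weight everywhere, and weight at least $1$ on $\sigma$. The function $-u_0$ contributes $-400g$ on the two axes. ∎

Let $\sigma=a+\sigma'$ be the segment of a light bar. For small $\varepsilon$ we have $|a|_\infty\le\eta$. For $0\le i\le g$ put
$$S_i=S\big((a_1,\dots,a_i,0,\dots,0),\ 0.9-2\eta i\big).$$
Lemma 11 applies to $\sigma$ and the star $S_g=S(a,0.8)$. It also applies to each of the $g$ segments of $S_i$ and the star $S_{i-1}$.

Add bounded integer multiples of these chains, so as to cancel the negative terms on $S_g,S_{g-1},\dots,S_1$ in turn. We obtain a chain of $O(g^2)$ bars, with zero boundary, whose weight is at least $\mathbf 1_\sigma-b\,\mathbf 1_{S(0,0.9)}$, where $b$ is bounded.

Do this for each bar of $G'$, and add bounded integer multiples of the resulting chains to $G'$. This produces a chain $G''$ of $g^{O(\log g)}$ bars with $\partial G''=\partial G'$ and with weight at least $-b'\,\mathbf 1_{S(0,0.9)}$. The constant $b'$ depends only on $g$.

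Finally choose $T>b'$. Then choose $\varepsilon$ small enough for the estimates above and so that every $s_j\ge0.9$. The chain $G$ has weight at least $T$ on $S(0,0.9)$. Hence $G+G''$ is nonzero, has nonnegative weights, and has zero boundary modulo $\Lambda$. This proves Theorem 4(b). ∎
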